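\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\mc}[1]{{\mathcal #1}}
\newcommand{\bb}[1]{{\mathbb #1}}
\newcommand{\eps}{\varepsilon}

\title[Non-local quasi-potentials]{Non-local quasi-potentials for closed driven lattice gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the stationary large deviations of a closed driven
lattice gas in one dimension need not be given by the integral of an
Einstein entropy. For an open set of monotone rates the stationary
rate functional is non-local, and the dynamical one is not of
Jensen--Varadhan type. For totally asymmetric rates of any finite
range, off an algebraic hypersurface, no stationary measure is Gibbs.
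In the totally asymmetric Katz--Lebowitz--Spohn family a stationary
Gibbs measure exists only in the known solvable case.
\end{abstract}
\maketitle

\section{Introduction}
\label{s:1}
Under hyperbolic scaling, the density of a driven lattice gas on the
torus $\bb T$ is expected to solve a scalar conservation law
\begin{equation}
\label{e:law}
u_t+f(u)_x=0
\end{equation}
Jensen and Varadhan \cite{J,V} proposed that a non-entropic solution
is observed with a probability exponentially small in its positive
entropy production. For the totally asymmetric simple exclusion
process (TASEP), a full large deviations principle is proved in
\cite{QT}. Functionals of the same kind, for general fluxes, were
introduced in \cite{BBMN,M}. Bellettini, Caselli and Mariani
\cite{BCM} showed that their quasi-potential is
\begin{equation}
\label{e:einstein}
\int_{\bb T}\!dx\,h(u(x))
\end{equation}
where $h$ is the Einstein entropy. The quasi-potential should be the
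rate functional of the invariant measure, and they read their result
as evidence that \eqref{e:einstein} and the Jensen--Varadhan
functional are universal for closed asymmetric systems.

Non-local rate functionals are known when the system is open
\cite{DLS,Ba,BZ,HY}, or has several conserved quantities \cite{G}. For
closed, translation invariant systems with one conserved quantity, the
classical solvable examples have product or Gibbs invariant measures,
and then \eqref{e:einstein} holds. The basic example with interactions
is due to Katz, Lebowitz and Spohn \cite{KLS}. Particles jump
according to
\begin{equation}
\label{e:kls}
0100\xrightarrow{\alpha}0010,\quad
1100\xrightarrow{\beta}1010,\quad
0101\xrightarrow{\gamma}0011,\quad
1101\xrightarrow{\delta}1011
\end{equation}
and an Ising measure is stationary if $\alpha+\delta=\beta+\gamma$.
For other rates the stationary measure is not explicit. Whether such
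measures are Gibbs, for some potential of possibly infinite range, is
an old question, see \cite{LS,EFS,ELS} and the references therein.
Negative answers are known for special models, such as the voter model
\cite{LS}, the two species TASEP \cite{Sp} and some cellular automata
\cite{FT}. In dimension $d\ge2$, long range correlations are predicted
for generic conservative dynamics \cite{GLMS}. In dimension one it is
customary to assume that the stationary states have short range
correlations, see e.g.\ \cite{S}. As for the dynamics, Barr\'e and
Feliachi \cite{BF} have argued against the universality of the
Jensen--Varadhan functional, by computing the cost of a non-entropic
shock in a particular particle model.

In this paper we show that \eqref{e:einstein} and the Gibbs property
are exceptional already in dimension one. To totally asymmetric rates
$c$ of finite range we associate a number $\kappa(c)$, which is a
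nonzero rational function of the rates. For \eqref{e:kls} it is a
nonzero multiple of $\alpha+\delta-\beta-\gamma$. We prove that a
stationary Gibbs measure, with any absolutely summable potential, can
exist only if $\kappa(c)=0$ (Theorem~\ref{t:gibbs}). Suppose further
that the rates are monotone and that their ratios are less than $2$.
If $\kappa(c)\ne0$, we prove that the stationary rate functional on
the torus is not of the form \eqref{e:einstein}, at any density, and
that the dynamical large deviations are not described by an entropy
functional, whatever the flux and the entropy. These last conclusions
persist when backward jumps at small rates are allowed
(Theorem~\ref{t:torus}). They apply to rates arbitrarily close to those
of TASEP.

The heuristic reason is the following. A large fluctuation is built by
sustaining non-entropic shocks. A shock between an almost full and an
almost empty region emits holes to the left and particles to the
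right, and these travel a macroscopic distance. A local free energy
requires the two emissions to be uncorrelated, up to the recoil of the
shock, and $\kappa$ measures the remaining correlation. In the proofs
we show that locality forces a certain two-parameter growth exponent
to be a sum of two functions of one variable. This is a version, on
the exponential scale, of the identity of Rains \cite{R} and of Emrah,
Janjigian and Sepp\"al\"ainen \cite{EJS} for models with product
invariant measures, see also \cite{LaS}. We then compute the exponent
to second order directly from the rates. No knowledge of the
stationary measure or of the hydrodynamic limit is needed.

\section{Preliminaries}
\label{s:2}

\subsection{Lattice gases}
Fix a range $R\ge2$. For $\eta\in\{0,1\}^{\bb Z}$ let
$(\tau_x\eta)_k:=\eta_{x+k}$, and let $\eta^{x,x+1}$ be obtained by
exchanging the sites $x$ and $x+1$. A function is \emph{local} if it
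depends on finitely many sites. Set
$\Omega:=\{\eta:\eta_0=1,\,\eta_1=0\}$. The \emph{rates} are two
nonnegative functions $c,c^-$ of $\eta_{1-R},\dots,\eta_R$. We assume
that $c>0$ exactly on $\Omega$, and that $c^-=0$ unless $\eta_0=0$,
$\eta_1=1$. The generator, on $\bb Z$ or on $\bb Z/N\bb Z$, is
\begin{equation*}
Lg(\eta):=\sum_x(c+c^-)(\tau_x\eta)\,[g(\eta^{x,x+1})-g(\eta)]
\end{equation*}
The system is \emph{totally asymmetric} if $c^-=0$. The \emph{step}
$\bar\eta$ is the configuration with $\bar\eta_x=1$ iff $x\le0$. We let
$\beta:=c(\bar\eta)$ and $\underline c:=\min_\Omega c$. We denote by
$\alpha$ the value of $c$ when site $0$ carries the only particle, and
by $\delta$ its value when site $1$ carries the only hole. This agrees
with \eqref{e:kls}, which is the general totally asymmetric system
with $R=2$.

Let $J_x(t)$ be the net number of jumps from $x$ to $x+1$ up to time
$t$. A \emph{height} of $\eta$ is a function with
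$\xi(x)-\xi(x-1)=\eta_x$. It evolves by $\xi(t,x):=\xi(x)-J_x(t)$.

We realize all processes with the same Poisson clocks, carrying uniform
marks. Then $|J_0(t)|$ is bounded by a Poisson variable. Moreover, the
probability that a chain of successive rings, with steps at most $R$,
covers a distance $n$ in time $T\ge1$ is at most $e^{CT-2n}$. Hence,
for $t\le T$ and for bounded $w$ and rates,
\begin{equation}
\label{e:speed}
e^{-CT}\le\bb E_\eta\,e^{-wJ_0(t)}\le e^{CT}
\end{equation}
and, by the Cauchy--Schwarz inequality, any change of the configuration
or of the dynamics outside $[-n,n]$ alters this expectation by at most
$e^{CT-n}$. Thus there is a constant $b$ such that the relative error
is at most $e^{-T}$ when $n\ge bT/2$. For the same reason, such
exponentials at finitely many bonds, at mutual distance at least $4bT$,
are asymptotically independent as $T\to\infty$. We refer to these facts
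as \emph{finite speed of propagation}.

The rates are \emph{monotone} if $c(\eta)\ge c(\eta')$ and
$c^-(\eta)\le c^-(\eta')$ whenever $\eta,\eta'$ have heights
$\xi\le\xi'$ with $\xi(0)=\xi'(0)$. In this case the coupling preserves
the order of heights with integer difference, since at a contact point
no jump can reverse it. The rates \eqref{e:kls} are monotone iff
$\alpha,\delta\in[\gamma,\beta]$. They remain monotone if one adds the
mirror images of the jumps \eqref{e:kls}, with rates multiplied by
$e^{-E}$. This is the Kawasaki dynamics of an Ising chain in a driving
field $E$.

\subsection{Gibbs measures}
We call a probability $\mu$ on $\{0,1\}^{\bb Z}$ \emph{Gibbs} if there
is a continuous function $\varphi$, not depending on $\eta_0$, such
that for all $x$
\begin{equation}
\label{e:dlr}
\frac{\mu(\eta_x=1\,|\,\eta_k,\,k\ne x)}
     {\mu(\eta_x=0\,|\,\eta_k,\,k\ne x)}=e^{\varphi(\tau_x\eta)}
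\qquad\mu\text{-a.s.}
\end{equation}
This includes all Gibbs measures of translation invariant, absolutely
summable potentials. We do not require $\mu$ to be translation
invariant.

Fill an interval $I$ of $n$ sites one site at a time, and use
\eqref{e:dlr} and the uniform continuity of $\varphi$. This gives
probabilities $\Pi_n$ on $\{0,1\}^n$ such that, uniformly in $I$ and in
the configurations,
\begin{equation}
\label{e:dec}
\mu(\eta_I=\zeta\,|\,\eta_{I^c})=\Pi_n(\zeta)\,e^{o(n)}
\end{equation}
Dividing long intervals into blocks, we obtain two standard
consequences. First, the pressure
$p(\lambda):=\lim_n\frac1n\log\mu(e^{\lambda\sum_I\eta_x})$ exists, and
$p(\lambda)-\max(\lambda,0)$ is bounded. Second, by Mogulskii's theorem
\cite{DZ} for the block product measures, the empirical density on any
bounded macroscopic interval satisfies a large deviations principle
with rate $\int h(u)$. Here $h\in C([0,1])$ is the Legendre transform
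of $p$.

\subsection{Local functionals and entropy functionals}
Let $U$ be the compact space of measurable $u:\bb T\to[0,1]$, with the
weak topology. A configuration on $\bb Z/N\bb Z$ is identified with a
step function in $U$. All large deviations principles have speed $N$,
and macroscopic time $T$ is microscopic time $NT$.

Fix $m\in(0,1)$, and consider the invariant measures with $mN+o(N)$
particles. Since $U$ is compact, every subsequence has a further
subsequence along which they satisfy a large deviations principle. We
call any rate obtained in this way a \emph{stationary rate
functional}. A rate functional is \emph{local} if, for some
$h\in C([0,1])$, it equals
\begin{equation*}
W_h(u):=\begin{cases}
\int_{\bb T}\!dx\,[h(u(x))-h(m)]&\text{if }\int_{\bb T}\!dx\,u=m\\
+\infty&\text{otherwise}\end{cases}
\end{equation*}
Since rate functionals are weakly lower semicontinuous, we may take $h$
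convex.

We call $\{I_T\}_{T>0}$ an \emph{entropy functional} if there are a
Lipschitz flux $f$ and a convex $h\in C([0,1])$ with the following
properties. The cost $I_T(u)$ is infinite unless $u$ is a weak solution
to \eqref{e:law} on $[0,T]\times\bb T$, and
\begin{equation}
\label{e:ent}
I_T(u)\ge\int_{\bb T}\!dx\,[h(u(T,x))-h(u(0,x))]
\end{equation}
with equality when $u(T-t,-x)$ is a Kruzhkov solution. The functionals
$H_T$ and $H^{JV}_T$ of \cite{BCM} are of this type when $f\in C^2$ is
nowhere affine and the Einstein entropy is bounded, see the proofs of
\cite[Lemma 5.1 and Theorem 3.1-(iii)]{BCM}. We say that $\{I_T\}$
\emph{governs the dynamics at density $m$} if the following holds for
every $T$ and every sequence of initial configurations converging to a
profile $u_0$ of mass $m$: the profile at time $T$ satisfies a large
deviations principle with rate
$u_1\mapsto\inf\{I_T(u):u(0)=u_0,\,u(T)=u_1\}$.

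\subsection{The coefficient $\kappa$}
\label{ss:kappa}
In this subsection $c^-=0$. We say that $x$ is a \emph{corner} of
$\eta$ if $\tau_x\eta\in\Omega$. Given $w,\theta\in\bb R$, set
\begin{equation}
\label{e:weights}
\omega_x:=e^{w\xi(x)-\theta x},\qquad z:=e^{\theta-w},\qquad
y:=e^{-\theta}
\end{equation}
A corner $x$ and its weight $\omega_x$ persist until the particle at
$x$ jumps. That jump may create a corner at $x-1$, of weight
$z\omega_x$, and one at $x+1$, of weight $y\omega_x$. Extend functions
on $\Omega$ by zero. Then
\begin{equation}
\label{e:many}
L\sum_x\omega_x\,G(\tau_x\eta)=\sum_x\omega_x\,(\mc LG)(\tau_x\eta),
\qquad\mc L:=\mc L_0+zA+yB
\end{equation}
where, for $\eta\in\Omega$,
\begin{align*}
\mc L_0G(\eta)&:=\sum_{x\ne0}c(\tau_x\eta)[G(\eta^{x,x+1})-G(\eta)]
 -c(\eta)G(\eta)\\
AG(\eta)&:=c(\eta)\,G(\tau_{-1}\eta^{0,1}),\qquad
BG(\eta):=c(\eta)\,G(\tau_{1}\eta^{0,1})
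\end{align*}
A \emph{defect} of $\eta\in\Omega$ is a particle at a site $x\ge2$ or a
hole at a site $x\le-1$. Under $\mc L_0$ the defects move away from the
origin, while $A$ adds a particle defect and $B$ adds a hole defect.
Let $\Omega_n$ be the set of configurations with at most $n$ defects,
and let $r(\eta):=\sum_xc(\tau_x\eta)$. We consider the condition
\begin{equation}
\label{e:W}
r(\eta)>\beta\qquad\text{for all }n\text{ and all }
\eta\in\Omega_n\setminus\{\bar\eta\}
\end{equation}
It holds if $\beta<2\underline c$, since each such $\eta$ has at least
two corners.

\begin{lemma}
\label{l:poisson}
Assume \eqref{e:W}. Let $g$ be local with $g(\bar\eta)=0$, and let
$n\ge1$. There is a local $G$ such that $G(\bar\eta)=0$ and
$(\mc L_0+\beta)G=g$ on $\Omega_n$. Its restriction to $\Omega_n$ is
unique.
\end{lemma}
\begin{proof}
Take $M\ge R$ such that $g$ depends on the sites in $[1-M,M]$. Let
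$x_1<x_2<\dots$ be the particle defects of $\eta\in\Omega_n$. Keep the
first $k$ of them, where $k$ is maximal with $x_l\le M+(l-1)R$ for all
$l\le k$, and erase the others. Do the same, symmetrically, with the
holes, and call the result $\pi\eta$.

The erased defects affect neither $g$, nor $c(\eta)$, nor the jump
rates of the kept defects. Their own jumps do not change $\pi\eta$.
Hence, for $G$ of the form $G\circ\pi$, the equation reduces to
\begin{equation}
\label{e:tri}
(\beta-r(\zeta))\,G(\zeta)
+\sum_{x\ne0}c(\tau_x\zeta)\,G(\pi\zeta^{x,x+1})=g(\zeta)
\end{equation}
for $\zeta$ in the finite set $\pi\Omega_n$. Each transition moves a
defect outwards or erases some defects, so the system is triangular.
The equation at $\bar\eta$ is trivial, and by \eqref{e:W} the others
have a unique solution with $G(\bar\eta)=0$.

On $\Omega_n$ this solution depends only on the sites in
$[1-M-nR,M+nR]$. We extend it to a local function by the value $0$ when
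this window contains more than $n$ defects. Finally, any local solution
is of the form $G\circ\pi$ for $M$ large, whence uniqueness.
\end{proof}

Assume \eqref{e:W}. Applying the lemma with $g=c-\beta$ and adding $1$,
we get a local $\psi$ with $\psi(\bar\eta)=1$ and
$(\mc L_0+\beta)\psi=0$ on $\Omega_2$. By induction in the triangular
system, $\psi>0$ everywhere. Let
\begin{equation*}
\Lambda_{10}:=A\psi(\bar\eta)>0,\qquad
\Lambda_{01}:=B\psi(\bar\eta)>0
\end{equation*}
Let $\psi_{10},\psi_{01}$ be local, vanish at $\bar\eta$, and solve on
$\Omega_1$
\begin{equation*}
(\mc L_0+\beta)\psi_{10}=\Lambda_{10}\psi-A\psi,\qquad
(\mc L_0+\beta)\psi_{01}=\Lambda_{01}\psi-B\psi
\end{equation*}
Finally define
\begin{gather*}
\Lambda_{20}:=A\psi_{10}(\bar\eta),\quad
\Lambda_{11}:=(A\psi_{01}+B\psi_{10})(\bar\eta),\quad
\Lambda_{02}:=B\psi_{01}(\bar\eta)\\
\Lambda(z,y):=-\beta+\Lambda_{10}z+\Lambda_{01}y+\Lambda_{20}z^2
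 +\Lambda_{11}zy+\Lambda_{02}y^2\\
\Psi:=\psi+z\psi_{10}+y\psi_{01}
\end{gather*}
Expand $(\mc L-\Lambda(z,y))\Psi$ in powers of $z,y$. The coefficients
are local functions, and those of degree $d\le2$ vanish on
$\Omega_{2-d}$. So there are $C$ and $M$ such that, for
$0<z,y\le\eps$ and $\eps$ small,
\begin{equation}
\label{e:approx}
C^{-1}\le\Psi\le C,\qquad
|(\mc L-\Lambda(z,y))\Psi|\le C\sum_{k=0}^3\eps^{3-k}\,
 \mathbf 1_{\{n_M\ge k\}}
\end{equation}
where $n_M$ is the number of defects in $[1-M,M]$. We set
\begin{equation}
\label{e:kappa}
\kappa(c):=\Lambda_{11}+\Lambda_{10}\Lambda_{01}
\Big(\frac1\alpha+\frac1\delta\Big)
\end{equation}

\begin{proposition}
\label{p:kappa}
On the set where \eqref{e:W} holds, $\kappa$ is given by a rational
function of the rates, which is not identically zero. For the rates
\eqref{e:kls}, with $s:=\alpha+\delta-\beta$,
\begin{equation}
\label{e:kappakls}
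\kappa=\frac{2\alpha\beta^2\delta}{s^3}\;\frac{s-\gamma}{s+\gamma}
\end{equation}
\end{proposition}
\begin{proof}
The systems \eqref{e:tri} can be chosen depending only on $R$, so
$\kappa$ is rational. The rates \eqref{e:kls} are admissible for every
$R$, and they satisfy \eqref{e:W} when they are close to $1$. It is
thus enough to prove \eqref{e:kappakls}.

Denote a configuration by the list of its defects in brackets. Since
$r\langle2\rangle=\alpha+\delta$, \eqref{e:W} gives $s>0$. If there is
at most one defect on each side, the particle jumps at rate $\alpha$,
the hole at rate $\delta$, and $\psi$ depends only on $\eta_{-1}$ and
$\eta_2$. We find
\begin{equation*}
\psi\langle2\rangle=\frac\alpha s,\qquad
\psi\langle-1\rangle=\frac\delta s,\qquad
\psi_*:=\psi\langle-1,2\rangle=\frac{2\alpha\delta}{s(s+\gamma)}
\end{equation*}
Thus $\Lambda_{10}=\alpha\beta/s$ and $\Lambda_{01}=\beta\delta/s$.
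Next, $B\psi\langle x\rangle$ equals $0$ for $x=2$, $\beta\psi_*$ for
$x=3$, and $\Lambda_{01}$ for $x\ge4$. Therefore
$\psi_{01}\langle x\rangle=0$ for $x\ge4$, and
\begin{equation*}
-\alpha\,\psi_{01}\langle3\rangle=\Lambda_{01}-\beta\psi_*,\qquad
-s\,\psi_{01}\langle2\rangle+\alpha\,\psi_{01}\langle3\rangle
 =\Lambda_{01}\alpha/s
\end{equation*}
This gives
$s\,\psi_{01}\langle2\rangle=\beta\psi_*-\Lambda_{01}(1+\alpha/s)$.
Symmetrically,
$s\,\psi_{10}\langle-1\rangle=\beta\psi_*-\Lambda_{10}(1+\delta/s)$.
Hence
\begin{equation*}
\Lambda_{11}=\beta\big(\psi_{01}\langle2\rangle
 +\psi_{10}\langle-1\rangle\big)
=\frac{2\beta^2}{s}\Big(\psi_*-\frac{\alpha\delta}{s^2}\Big)
 -\frac{\beta^2(\alpha+\delta)}{s^2}
\end{equation*}
The last term cancels in \eqref{e:kappa}, and \eqref{e:kappakls}
follows.
\end{proof}

\section{Stationary measures and quasi-potentials}
\label{s:3}
Our results are the following two theorems.

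\begin{theorem}
\label{t:gibbs}
Consider totally asymmetric rates on $\bb Z$.
\begin{itemize}
\item[(i)] If a Gibbs measure is stationary, then \eqref{e:W} holds and
$\kappa(c)=0$.
\item[(ii)] For every $R\ge2$, the rates admitting a stationary Gibbs
measure lie in the zero set of a nonzero polynomial.
\item[(iii)] The rates \eqref{e:kls} admit a stationary Gibbs measure
if and only if $\alpha+\delta=\beta+\gamma$.
\end{itemize}
\end{theorem}

\begin{theorem}
\label{t:torus}
Let $(c,0)$ be monotone, with $\beta<2\underline c$ and
$\kappa(c)\ne0$. There is a neighborhood of $(c,0)$ such that the
following hold for all monotone rates of range $R$ in it, and all
$m\in(0,1)$.
\begin{itemize}
\item[(i)] No stationary rate functional at density $m$ is local.
\item[(ii)] No entropy functional governs the dynamics at density $m$.
\item[(iii)] No Gibbs measure is stationary on $\bb Z$.
\end{itemize}
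\end{theorem}

For instance, Theorem~\ref{t:torus} applies to \eqref{e:kls} with
$\alpha=\beta=\delta=1$ and any $\gamma\in(1/2,1)$, in an infinite or
sufficiently large field $E$. Statements (ii) and (iii) of
Theorem~\ref{t:gibbs} follow from (i) and Proposition~\ref{p:kappa}.
The converse implication in (iii) is the result of \cite{KLS}.

We do not prove that the stationary rate functional is independent of
the subsequence, and we do not treat weak fields. Non-locality is
detected on profiles that take values close to $0$ and to $1$. The
theorems say nothing about the decay of covariances.

Both proofs compare four pairs of chemical potentials. Let $p$ be a
convex function whose slope tends to $0$ at $-\infty$ and to $1$ at
$+\infty$. To a pair $(\lambda,\lambda')$ we associate
\begin{equation}
\label{e:wtheta}
w:=\lambda-\lambda',\qquad\theta:=p(\lambda)-p(\lambda')
\end{equation}
and then $z,y$ by \eqref{e:weights}. Fix $K\ge1$ and $\eps\in(0,1)$. By
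continuity, there is a pair $(\lambda_1,\lambda_1')$ with $z=y=\eps$,
that is, with $w=2\theta=2\log(1/\eps)$. Set
\begin{equation}
\label{e:four}
\begin{aligned}
\lambda_2&:=\lambda_1+K,&\qquad Q&:=K-p(\lambda_2)+p(\lambda_1)\\
\lambda_2'&:=\lambda_1'-K,&\qquad P&:=p(\lambda_1')-p(\lambda_2')
\end{aligned}
\end{equation}
By convexity $P,Q\in[0,K/2]$. The values associated with
$(\lambda_i,\lambda_j')$, $i,j=1,2$, are
\begin{equation}
\label{e:zy}
z_{ij}=\eps\,e^{(j-1)(P-K)-(i-1)Q},\qquad
y_{ij}=\eps\,e^{(i-1)(Q-K)-(j-1)P}
\end{equation}
They all lie in $[\eps e^{-3K/2},\eps]$.

\begin{lemma}
\label{l:four}
Assume \eqref{e:W}. Fix $K\ge1$ and
$0\le\chi\le\frac12\min(\alpha,\delta)$. Suppose that for small $\eps$
there are nonnegative numbers $P,Q=O(\eps)$ and numbers $\Delta_{ij}$
such that, with the notation \eqref{e:zy},
\begin{itemize}
\item[(a)] $\Delta_{ij}=\Lambda(z_{ij},y_{ij})+O(\eps^3)$;
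\item[(b)] $\Delta_{11}-\Delta_{12}-\Delta_{21}+\Delta_{22}=0$;
\item[(c)] $|\Delta_{11}-\Delta_{12}-\alpha P|\le\chi P+o(\eps)$ and
$|\Delta_{11}-\Delta_{21}-\delta Q|\le\chi Q+o(\eps)$.
\end{itemize}
Then $|\kappa(c)|\le C\chi$, where $C$ depends only on $c$.
\end{lemma}
\begin{proof}
Let $\bar\eps:=(1-e^{-K})\eps$. The alternating sum in (b), applied to
$z_{ij}$, gives $\eps(1-e^{P-K})(1-e^{-Q})=\bar\eps Q+O(\eps^3)$. For
$y_{ij}$ it gives $\bar\eps P+O(\eps^3)$, and for $z_{ij}y_{ij}$ it
gives $\bar\eps^2$. For $z_{ij}^2$ and $y_{ij}^2$ it gives $O(\eps^3)$.
By (a) and (b),
\begin{equation}
\label{e:mixed}
\Lambda_{11}+\Lambda_{10}\,Q/\bar\eps+\Lambda_{01}\,P/\bar\eps=O(\eps)
\end{equation}
By (a) we also have
$\Delta_{11}-\Delta_{12}=\Lambda_{10}\bar\eps+O(\eps^2)$. So (c) gives
$|P/\bar\eps-\Lambda_{10}/\alpha|\le C\chi+o(1)$. In the same way,
$|Q/\bar\eps-\Lambda_{01}/\delta|\le C\chi+o(1)$. Insert these bounds in
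\eqref{e:mixed}.
\end{proof}

\section{Proof of Theorem~\ref{t:gibbs}}
\label{s:4}
In this section $c^-=0$, and $\mu$ is a stationary Gibbs measure with
pressure $p$. Given $(\lambda,\lambda')$ and $n\ge2$, let $\mc M_n$ be
the set of probabilities on $\Omega$ whose conditional odds, as in
\eqref{e:dlr}, equal $e^{\lambda+\varphi(\tau_x\eta)}$ for
$-n\le x\le-1$ and $e^{\lambda'+\varphi(\tau_x\eta)}$ for
$2\le x\le n$. The operator $\mc L$ is defined through \eqref{e:wtheta}.
The theorem is a consequence of two lemmas.

\begin{lemma}
\label{l:W}
Condition \eqref{e:W} holds.
\end{lemma}

\begin{lemma}
\label{l:static}
Given a finite set $\mc Q\subset\bb R$, there are functions
$F^l,F^r:\mc Q\to\bb R$ with the following property. For all
$\lambda,\lambda'\in\mc Q$, all $n$, and all local $G\ge0$ with
$\inf_{\nu\in\mc M_n}\nu(G)>0$,
\begin{equation*}
\inf_{\nu\in\mc M_n}\frac{\nu(\mc LG)}{\nu(G)}
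\le F^l(\lambda)+F^r(\lambda')\le
\sup_{\nu\in\mc M_n}\frac{\nu(\mc LG)}{\nu(G)}
\end{equation*}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{t:gibbs}-(i)]
Take the four potentials \eqref{e:four} with $K=1$, and let
$\Delta_{ij}:=F^l(\lambda_i)+F^r(\lambda_j')$. Then (b) of
Lemma~\ref{l:four} holds. Since $p(\lambda)-\max(\lambda,0)$ is
bounded, $e^{-\lambda_i}$ and $e^{\lambda_j'}$ are of order $\eps$. As
$\varphi$ is bounded, under any $\nu\in\mc M_n$ the probability of
defects at $k$ given sites of $[-n,n]$ is at most $(C\eps)^k$. By
\eqref{e:approx}, Lemma~\ref{l:static} with $G=\Psi$ yields (a).

To prove (c), let $\rho:=e^{\varphi(\mathbf 0)}$ and
$\rho':=e^{-\varphi(\mathbf 1)}$, where $\mathbf 0$ and $\mathbf 1$ are
the empty and the full configurations. Take for $G$ the indicator of
$\{n_M=0\}$, with $M>R$, and take $n=2M$. Then $AG=BG=0$. The event
$\{n_M=0\}$ is left at rate $\beta$. It is entered only when a single
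defect, at $M$ or at $1-M$, jumps out of the window. Hence
\begin{equation*}
\nu(\mc LG)=-\beta\,\nu(G)+\alpha\,\nu(\eta_M=1)
 +\delta\,\nu(\eta_{1-M}=0)+O(\eps^2)
\end{equation*}
With probability $1-O(\eps)$ there is no other particle within distance
$M-1$ of the site $M$. By the continuity of $\varphi$, it follows that
$e^{-\lambda_j'}\nu(\eta_M=1)\to\rho$, uniformly in $\nu$, as
$\eps\to0$ and then $M\to\infty$. The same applies to the holes. Since
$\Delta_{ij}$ does not depend on $M$,
\begin{equation}
\label{e:first}
\Delta_{ij}=-\beta+\alpha\rho\,e^{\lambda_j'}
 +\delta\rho'\,e^{-\lambda_i}+o(\eps)
\end{equation}
The same continuity argument applies to $\mu$ tilted by a constant
potential $\lambda$ on a long interval. The mean density is
$\rho e^{\lambda}(1+o(1))$ as $\lambda\to-\infty$, and the mean density
of holes is $\rho'e^{-\lambda}(1+o(1))$ as $\lambda\to+\infty$.
Integrating in $\lambda$,
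\begin{equation*}
P=\rho\,(e^{\lambda_1'}-e^{\lambda_2'})+o(\eps),\qquad
Q=\rho'(e^{-\lambda_1}-e^{-\lambda_2})+o(\eps)
\end{equation*}
Together with \eqref{e:first}, this gives $P,Q=O(\eps)$ and (c) with
$\chi=0$. By Lemma~\ref{l:four}, $\kappa(c)=0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:W}]
Let $\zeta$ differ from $\bar\eta$ at finitely many sites, and let
$C_n(\zeta)$ be the event that $\eta=\zeta$ on $[1-n,n]$. For large $n$,
no jump across the two end bonds can leave $C_n(\zeta)$. Stationarity
thus gives
\begin{equation*}
r(\zeta)\,\mu(C_n(\zeta))
=\sum_{x:\,\zeta_x=0,\,\zeta_{x+1}=1}
 c(\tau_x\zeta^{x,x+1})\,\mu(C_n(\zeta^{x,x+1}))+b_n(\zeta)
\end{equation*}
where $b_n(\zeta)$ is the probability flux into $C_n(\zeta)$ through
the end bonds. In particular $b_n(\bar\eta)=\beta\mu(C_n(\bar\eta))$.

Flip one by one the sites where $\zeta$ and $\bar\eta$ differ. By
\eqref{e:dlr}, on configurations equal to $\bar\eta$ in $[2-n,n-1]$ the
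density of this map converges uniformly to a constant $v(\zeta)>0$.
Hence both $\mu(C_n(\zeta))/\mu(C_n(\bar\eta))$ and
$b_n(\zeta)/b_n(\bar\eta)$ tend to $v(\zeta)$, and
\begin{equation}
\label{e:balance}
(r(\zeta)-\beta)\,v(\zeta)
=\sum_{x:\,\zeta_x=0,\,\zeta_{x+1}=1}
 c(\tau_x\zeta^{x,x+1})\,v(\zeta^{x,x+1})
\end{equation}
If $\zeta\in\Omega\setminus\{\bar\eta\}$, the sum is not empty.
\end{proof}

\begin{remark}
With more than one particle per site, this balance alone can exclude
Gibbs measures. Consider the totally asymmetric $k$-exclusion process
\cite{Se}, with $k\ge2$. A particle jumps to the right at rate $1$ from
each nonempty site, unless the target has $k$ particles. The
configuration $\zeta=\dots kk\,1\,00\dots$ has no predecessor, and it
has total jump rate $2$, whereas the step $\dots kk\,00\dots$ has total
rate $1$. Thus \eqref{e:balance} would read $v(\zeta)=0$. Hence no
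stationary measure of this process has positive, continuous, translation
invariant one-site conditional probabilities.
\end{remark}

\begin{proof}[Proof of Lemma~\ref{l:static}]
Fix $\varsigma\in(0,1)$ and a large $T$. Then let $N$ be a much larger
even integer. For $|x|\le N/2$ set
\begin{equation*}
E_x:=\exp\Big\{\lambda\sum_{-N<k\le x}\eta_k
 +\lambda'\sum_{x<k\le N}\eta_k-\theta x\Big\}
=e^{-\lambda\xi(-N)}\,\omega_x\,e^{\lambda'\xi(N)}
\end{equation*}
Let $I^l$ and $I^r$ be the intervals of radius $bT$ around $-N$ and
$N$. For $t\le T$ define
\begin{equation*}
Y^l_t(\eta):=\bb E_\eta\,e^{\lambda J_{-N}(t)},\qquad
Y^r_t(\eta):=\bb E_\eta\,e^{-\lambda'J_N(t)}
\end{equation*}
Here the dynamics is confined to $I^l$, respectively $I^r$, and the
outer sites are regarded as empty. Finally let
\begin{equation*}
Z_t(G):=\sum_{|x|\le N/2}e^{-\varsigma|x|}\,
 \mu\big(E_x\,G(\tau_x\eta)\,Y^l_t\,Y^r_t\big)
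\end{equation*}
and write $Z_t$ for $Z_t(\mathbf 1_\Omega)$. The factors $Y_t^l,Y_t^r$
do not depend on the sites near $x$. Therefore
$\nu_t(G):=Z_t(G)/Z_t$ defines an element of $\mc M_n$ for $N$ large.

\emph{Step 1: Stationarity.} We claim that, for $N$ large,
\begin{equation}
\label{e:ode}
\big|\partial_tZ_t(G)+Z_t(\mc LG)\big|\le C(\varsigma+e^{-T})\,Z_t
\end{equation}
where $C$ does not depend on $\varsigma,T,N$. The function integrated
in $Z_t(G)$ is local, and it is the product of
\begin{equation*}
e^{-\lambda\xi(-N)}Y^l_t,\qquad
\sum_{|x|\le N/2}e^{-\varsigma|x|}\omega_xG(\tau_x\eta),\qquad
e^{\lambda'\xi(N)}Y^r_t
\end{equation*}
No jump changes two of these factors, so $L$ acts by the Leibniz rule.

The first and the third factors solve the backward equation for the
confined dynamics. Its generator differs from $L$ by a bounded number
of jumps near the ends of $I^l$ and $I^r$. By finite speed of
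propagation, these jumps contribute a relative error $O(e^{-T})$.

On the second factor we use \eqref{e:many}. The variation of
$e^{-\varsigma|x|}$ between neighboring sites gives an error
$O(\varsigma)Z_t$. There remain the terms at $x=\pm N/2$. By
\eqref{e:dec} and the choice of $\theta$, we have
$\mu(E_x)=e^{N(p(\lambda)+p(\lambda'))+o(N)}$ for $x=0,\pm N/2$. By
\eqref{e:speed} and \eqref{e:dlr}, $Z_t\ge C^{-1}e^{-CT}\mu(E_0)$. So
those terms are at most $e^{-\varsigma N/2+o(N)}Z_t$. Since $\mu$
annihilates $L$ on local functions, \eqref{e:ode} follows.

\emph{Step 2: Decoupling.} Dividing \eqref{e:ode} by $Z_t(G)$ and
integrating, we get
\begin{equation}
\label{e:avg}
\frac1T\log\frac{Z_0}{Z_T}
=\frac1T\int_0^T\!dt\,\frac{\nu_t(\mc LG)}{\nu_t(G)}
 +O(\varsigma+T^{-1})
\end{equation}
The ratio $Z_T/Z_0$ is an expectation of $Y^l_TY^r_T$ under a tilt of
$\mu$. Condition on the complement of $I^l$, and then on the complement
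of $I^r$. By \eqref{e:dec},
\begin{equation*}
\log(Z_T/Z_0)=a^l_T(\lambda)+a^r_T(\lambda')+o(T)
\end{equation*}
uniformly in $N$ and $\varsigma$. Here $e^{a^l_T(\lambda)}$ is the mean
of $Y^l_T$ under $\Pi_{|I^l|}$ tilted by $\lambda$ on the right half of
$I^l$, and $a^r_T(\lambda')$ is defined similarly. These two numbers do
not depend on $N$, $\varsigma$ or $G$, and they are $O(T)$ by
\eqref{e:speed}. Let $F^l,F^r$ be the limits of $-a^l_T/T$ and
$-a^r_T/T$ along a common subsequence. Letting $T\to\infty$ along it in
\eqref{e:avg}, and then $\varsigma\to0$, we conclude.
\end{proof}

\section{Proof of Theorem~\ref{t:torus}}
\label{s:5}
Let $\omega_x(t):=e^{w\xi(t,x)-\theta x}$. For the process on $\bb Z$
define
\begin{align*}
\Lambda^+(w,\theta)&:=\inf_{t,n\ge1}\frac1t\log\Big[(2n+1)
 \sup_\eta\fr ac{\bb E_\eta\,\omega_0(t)}{\sum_{|x|\le n}\omega_x(0)}\Big]\\
\Lambda^-(w,\theta)&:=\sup_{t\ge1,\,x\in\bb Z}\frac1t\log
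 \bb E_{\bar\eta}\,\omega_x(t)
\end{align*}
where in the second line $\xi(0,0)=0$. By finite speed of propagation,
each expression under the infimum or the supremum is continuous in $w$,
$\theta$ and the rates. So $\Lambda^+$ is upper semicontinuous and
$\Lambda^-$ is lower semicontinuous, jointly in these variables.

The first lemma extracts an additive structure from locality. The other
two estimate the exponents for totally asymmetric rates. The proofs are
given after that of the theorem.

\begin{lemma}
\label{l:additive}
Let the rates be monotone, and suppose that one of the conclusions of
Theorem~\ref{t:torus} fails. Then there is a convex function $p$, with
asymptotic slopes $0$ and $1$, with the following property. For every
finite $\mc Q\subset\bb R$ there is $F:\mc Q\to\bb R$ such that, for
distinct $\lambda,\lambda'\in\mc Q$ and with the notation
\eqref{e:wtheta},
\begin{equation*}
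F(\lambda')-F(\lambda)\le\Lambda^+(w,\theta)
\end{equation*}
If $\lambda>\lambda'$, then also
$F(\lambda')-F(\lambda)\ge\Lambda^-(w,\theta)$.
\end{lemma}

\begin{lemma}
\label{l:dilute}
Let $(c,0)$ be monotone, $K\ge1$ and $0\le P\le K/2$. Then
\begin{align}
\Lambda^+(K,P)&\le-\underline c\,(1-e^{-P})(1-e^{P-K})\label{e:d1}\\
\Lambda^+(K,P)&\le-\alpha\,(1-e^{-P})(1-e^{RP-K})\label{e:d2}\\
\Lambda^+(-K,-P)&\le(e^P-1)(\alpha+\beta e^{RP-K})\label{e:d3}
\end{align}
The same bounds hold for $\Lambda^+(K,K-P)$ and $\Lambda^+(-K,P-K)$,
respectively, with $\delta$ in place of $\alpha$.
\end{lemma}

\begin{lemma}
\label{l:wall}
Let $(c,0)$ be monotone with $\beta<2\underline c$. There is $C$ such
that, if $\eps$ is small, $z,y\le\eps$ and $\theta/w\in[2/5,3/5]$, then
\begin{equation*}
\Lambda^+(w,\theta)\le\Lambda(z,y)+C\eps^3,\qquad
\Lambda^-(w,\theta)\ge\Lambda(z,y)-C\eps^3
\end{equation*}
\end{lemma}

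\begin{proof}[Proof of Theorem~\ref{t:torus}]
Suppose that some conclusion fails along a sequence of monotone rates
converging to $(c,0)$. Fix $K$ and $\eps$. For each element of the
sequence, take $p$ from Lemma~\ref{l:additive}, the four potentials
\eqref{e:four}, and the corresponding $F$. Set
$\Delta_{ij}:=F(\lambda_j')-F(\lambda_i)$. Then (b) of
Lemma~\ref{l:four} holds, and
\begin{gather}
\Lambda^-(w_{ij},\theta_{ij})\le\Delta_{ij}\le
 \Lambda^+(w_{ij},\theta_{ij})\label{e:s1}\\
-\Lambda^+(K,P)\le\Delta_{11}-\Delta_{12}\le\Lambda^+(-K,-P)
 \label{e:s2}\\
-\Lambda^+(K,K-Q)\le\Delta_{11}-\Delta_{21}\le\Lambda^+(-K,Q-K)
 \label{e:s3}
\end{gather}
Here $w_{ij},\theta_{ij}$ correspond to \eqref{e:zy}, and
$P,Q\in[0,K/2]$. By compactness and semicontinuity we may pass to the
limit along a subsequence. We obtain numbers $P,Q,\Delta_{ij}$ that
satisfy (b) and \eqref{e:s1}--\eqref{e:s3} for the rates $(c,0)$.

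Now let $\eps\to0$ with $K$ fixed. Then $\theta_{ij}/w_{ij}\to1/2$, so
Lemma~\ref{l:wall} and \eqref{e:s1} give (a). In particular the middle
terms of \eqref{e:s2} and \eqref{e:s3} are $O(\eps)$. By \eqref{e:d1}
and its analogue for the holes, $P,Q=O(\eps)$. By \eqref{e:d2},
\eqref{e:d3} and their analogues, (c) holds with
$\chi=\beta e^{-K}$. For large $K$, Lemma~\ref{l:four} thus gives
$|\kappa(c)|\le Ce^{-K}$. This contradicts $\kappa(c)\ne0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:additive}]
Suppose first that (i) or (ii) fails. We claim that there are a convex
$h\in C([0,1])$ and, along a subsequence, initial laws for which the
profile at every time $T\ge0$ satisfies a large deviations principle
with rate $W_h$.

If (i) fails, take the invariant measures. If (ii) fails, let
$(u_k,W_h(u_k))_{k\ge1}$ be dense in the graph of $W_h$. Give a
discretization of $u_k$ a probability proportional to
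$e^{-NW_h(u_k)-k}$. These laws have rate $W_h$. The principle assumed
at time $T$ holds along all converging sequences of initial data, so
that its Laplace form holds uniformly in the data. By Varadhan's lemma
\cite{DZ}, the rate at time $T$ is therefore
$u_1\mapsto\inf\{W_h(u(0))+I_T(u):u(T)=u_1\}$. This equals $W_h$, by
\eqref{e:ent} and its equality case.

If (iii) fails, let $h$ be the Legendre transform of the pressure. In
all cases let $p(\lambda):=\max_v[\lambda v-h(v)]$, and let $v_\lambda$
be a maximizer. Since $h$ is bounded, $v_\lambda$ tends to $0$ and to
$1$ as $\lambda\to-\infty$ and $\lambda\to+\infty$. Enlarging $\mc Q$,
we assume that it contains $0$ and two values $\lambda_\pm$ with
$v_{\lambda_-}<m<v_{\lambda_+}$.

\emph{Step 1: The contribution of one jump of the potential.} Fix $T>0$
and $\lambda,\lambda'\in\mc Q$, and consider
\begin{equation*}
\Xi_N(\eta):=\frac1N\log\bb E_\eta\,e^{-wJ_0(NT)}
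\end{equation*}
By finite speed of propagation, $\Xi_N$ depends, up to $o(1)$, only on
the sites in $[-bNT,bNT]$, where $b$ depends on $\mc Q$ but not on $T$.
By monotonicity, if two initial heights differ by at most an integer
$k$, then the currents differ by at most $2k$. So, along a subsequence,
$\Xi_N$ converges uniformly to a weakly continuous function $\Xi(u)$ of
the profile on $[-bT,bT]$. For $x\in\bb R$ let
\begin{equation*}
\mc I_x(u):=\int_{-\infty}^x[h(u)-\lambda u+p(\lambda)]
 +\int_x^{\infty}[h(u)-\lambda'u+p(\lambda')]\ge0
\end{equation*}
Set $\phi(x):=\int_0^xu$. Then
\begin{equation}
\label{e:shift}
\mc I_0(u)=\mc I_x(u)+w\phi(x)-\theta x
\end{equation}
Define
\begin{equation*}
\Delta(\lambda,\lambda'):=\frac1T\max_u\,[\Xi(u)-\mc I_0(u)]
\end{equation*}
The maximum is attained, by compactness and lower semicontinuity, at a
profile equal to $v_\lambda$ on $(-\infty,-bT)$ and to $v_{\lambda'}$
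on $(bT,\infty)$.

\emph{Step 2: Bounds on $\Delta$.} Fix $t,n$, and let $\Gamma$ be the
quantity in square brackets in the definition of $\Lambda^+$. By the
Markov property,
$\bb E_\eta\,\omega_0(kt)\le\Gamma^k\max_{|x|\le kn}\omega_x(0)$. Take
$k=\lfloor NT/t\rfloor$, and use \eqref{e:speed} for the remaining
time. Optimizing over $t,n$ and using \eqref{e:shift}, we get
\begin{equation*}
\Xi(u)\le T\Lambda^+(w,\theta)+\sup_x[w\phi(x)-\theta x]
\le T\Lambda^+(w,\theta)+\mc I_0(u)
\end{equation*}
Thus $\Delta\le\Lambda^+$.

Let now $w>0$, and fix $t\ge1$ and $j\in\bb Z$. Among the heights with a
given value at a site, the lowest is that of the step at this site. By
monotonicity and the Markov property,
\begin{equation*}
\bb E_\eta\,\omega_0(kt)\ge\omega_{-kj}(0)\,
 \big[\bb E_{\bar\eta}\,\omega_j(t)\big]^k
\end{equation*}
Hence, with $x:=-jT/t$,
\begin{equation*}
\Xi(u)\ge w\phi(x)-\theta x+\frac Tt\log\bb E_{\bar\eta}\,\omega_j(t)
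\end{equation*}
Choosing $u$ with $\mc I_x(u)=0$, we obtain $\Delta\ge\Lambda^-$ from
\eqref{e:shift}.

\emph{Step 3: Sums over cycles vanish.} Consider first the torus. Let
$\lambda(\cdot)$ be a step function with values in $\mc Q$, on at most
four arcs of length at least $4bT$, and taking both values
$\lambda_\pm$. The change in time of $\sum_x\lambda(x/N)\eta_x$ is the
sum of the terms $(\lambda'-\lambda)J$ over the jumps of
$\lambda(\cdot)$. By finite speed of propagation these terms are
asymptotically independent, given the initial configuration. We apply
Varadhan's lemma to $\exp\sum_x\lambda(x/N)\eta_x$, at time $0$ and at
time $T$. With $\mc I(u):=\int_{\bb T}[h(u)-\lambda u+p(\lambda)]$, this
gives
\begin{equation}
\label{e:cycle}
\max_{\int u=m}\,[-\mc I(u)]
=\max_{\int u=m}\Big[\sum_{\rm jumps}\Xi(u)-\mc I(u)\Big]
\end{equation}
Without the constraint, the two maxima are $0$ and
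$T\sum_{\rm jumps}\Delta$, whatever the lengths of the arcs. Both are
attained at profiles that equal $v_\lambda$ on each arc, except for
fixed shapes within distance $bT$ of the jumps.

If $T$ is small, we can adjust the lengths of the arcs carrying
$\lambda_\pm$ so that either one of these two profiles has mass $m$.
Doing so for the first, \eqref{e:cycle} gives $\sum\Delta\ge0$. Doing
so for the second, it gives $\sum\Delta\le0$. Hence $\sum\Delta=0$. Set
$F(\lambda):=-\Delta(\lambda,\lambda_-)$. The cycles
$(\lambda_-,\lambda_+,\lambda)$ and
$(\lambda_-,\lambda_+,\lambda,\lambda')$ then give
$\Delta(\lambda,\lambda')=F(\lambda')-F(\lambda)$.

If (iii) fails, we argue on $\bb Z$ with $\lambda(\cdot)$ of compact
support. Then \eqref{e:cycle} holds with no constraint on the mass. The
cycles $(0,\lambda)$ and $(0,\lambda,\lambda')$ give the same
conclusion, with $F(\lambda):=\Delta(0,\lambda)$.
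\end{proof}

In the last two proofs we use the following consequence of finite speed
of propagation. Let $n=\lceil bt\rceil$, with $t$ large. Up to a factor
$2$ in $\bb E_\eta\,\omega_0(t)$, we may replace $\eta$ outside
$[-n,n]$ by any configuration. We call this \emph{padding}. If, for a
suitable padding,
$\bb E_\eta\,\omega_0(t)\le e^{t\Lambda+o(t)}\max_{|x|\le n}\omega_x(0)$
uniformly in $\eta$, then $\Lambda^+\le\Lambda$.

\begin{proof}[Proof of Lemma~\ref{l:dilute}]
Let $(w,\theta)=(K,P)$. Pad with particles on the left and holes on the
right, and let $\Phi:=\sum_x\eta_x\omega_x$. Then $\omega_0\le\Phi$, and
initially $\Phi\le Cn\max_{|x|\le n}\omega_x$. A jump multiplies the
weight of the jumping particle by $e^{-P}$ and leaves the other weights
unchanged. So
\begin{equation*}
L\Phi=-(1-e^{-P})\sum_xc(\tau_x\eta)\,\omega_x
\end{equation*}
If the next particle is at distance at most $d$ ahead of a given one,
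the weight of the latter is at most $e^{dP-K}$ times that of the former.
Particles of this kind thus carry at most a fraction $e^{dP-K}$ of
$\Phi$. For $d=1$, the other particles jump at rate at least
$\underline c$. For $d=R$, by monotonicity, they jump at rate at least
$\alpha$. Gronwall's inequality gives \eqref{e:d1} and \eqref{e:d2}.

For $(w,\theta)=(-K,-P)$, pad with holes on the left and particles on
the right. Then $\omega_0\le e^K\Phi$, and a jump multiplies a weight by
$e^P$. The particles having another one within distance $R$ behind them
carry at most a fraction $e^{RP-K}$ of $\Phi$. By monotonicity they jump
at rate at most $\beta$, and the others at rate at most $\alpha$. This
gives \eqref{e:d3}.

Finally, the map $\eta_x\mapsto1-\eta_{1-x}$ preserves the class of
monotone totally asymmetric rates. It exchanges $\alpha$ and $\delta$,
and it sends $(w,\theta)$ to $(w,w-\theta)$.
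\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:wall}]
We work with configurations that are full far to the left and empty far
to the right. We first correct $\Psi$ to a supersolution and to a
subsolution, and then compare with a flat and with a step initial
condition.

\emph{Step 1: Lyapunov functions.} Fix $\vartheta\in(0,1)$ and $g>0$
such that
\begin{equation*}
\underline c+\underline c\,(1-\vartheta)(1-\vartheta^2)\ge\beta+2g
\end{equation*}
If the particle defects of $\eta\in\Omega$ are $x_1<x_2<\dots$, set
\begin{equation*}
S_0:=1,\qquad S_k:=\sum_{l\ge k}\vartheta^{\,2x_l-3l}\quad(k\ge1)
\end{equation*}
Define $S_k'$ in the same way for the hole defects, written as
$1-x_l$. Let $\mc V_k:=\sum_{i+j=k}S_iS_j'$.

If $x_{l+1}=x_l+1$, the term $l$ of $S_k$ is $\vartheta$ times the term
$l+1$. So the defects that are free to jump carry at least a fraction
$1-\vartheta$ of $S_k$, and a jump multiplies the corresponding term by
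$\vartheta^2$. Since $c\ge\underline c$ on $\Omega$, we get
$\mc L_0\mc V_k\le-(\beta+2g)\mc V_k$ for $k\ge1$.

The transition in $A$ inserts a particle at site $2$ and shifts the
other defects by one site. After it, $S_k$ is at most $C(S_{k-1}+S_k)$
and $S_k'$ is at most $CS_k'$. The case of $B$ is symmetric. Hence, if
$\Lambda'=-\beta+O(\eps)$ and $\eps$ is small,
\begin{equation}
\label{e:lyap}
(\mc L-\Lambda')\,\mc V_k\le-g\,\mc V_k+C\eps\,\mc V_{k-1},
\qquad k=1,2,3
\end{equation}
Moreover $\mathbf 1_{\{n_M\ge k\}}\le C\mc V_k$. Let
$\mc V:=\sum_{k=1}^3C_k\,\eps^{3-k}\mc V_k$, and choose $C_3$, $C_2$,
$C_1$, $C_0$ large, in this order. By \eqref{e:approx} and
\eqref{e:lyap}, with $\Lambda=\Lambda(z,y)$,
\begin{equation}
\label{e:supersub}
\begin{aligned}
\mc L(\Psi+\mc V)&\le(\Lambda+C_0\eps^3)(\Psi+\mc V)\\
\mc L(\Psi-\mc V)&\ge(\Lambda-C_0\eps^3)(\Psi-\mc V)
\end{aligned}
\end{equation}

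\emph{Step 2: Conclusion.} Along the evolution, a corner that sees $i$
particle defects and $j$ hole defects has weight $z^iy^j$, up to a fixed
constant. The values of $\mc V$ and $\mc L\mc V$ there are at most
$C^{1+i+j}$, and each pair $(i,j)$ occurs for at most one corner. So
the sums in \eqref{e:many} with $G=\Psi\pm\mc V$ are bounded, and
Dynkin's formula applies. Let $\Phi$ be the sum of $\omega_x$ over the
corners. By \eqref{e:approx} and \eqref{e:supersub}, and since
$\mc V(\bar\eta)=0$,
\begin{align}
\bb E_\eta\,\Phi(t)&\le Ce^{t(\Lambda+C_0\eps^3)}
 \sum_{x\ {\rm corner}}\omega_x(0)\,[1+\mc V(\tau_x\eta)]\label{e:up}\\
\bb E_{\bar\eta}\,\Phi(t)&\ge C^{-1}e^{t(\Lambda-C_0\eps^3)}
 \label{e:low}
\end{align}
Starting from the step, $\omega_x(t)\le\omega_x(0)\le\eps^{|x|}$. So
\eqref{e:low} gives, for large $t$, a site $|x|\le Ct$ with
$\bb E_{\bar\eta}\,\omega_x(t)\ge(Ct)^{-1}e^{t(\Lambda-C_0\eps^3)}$.
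This proves the bound on $\Lambda^-$.

For the bound on $\Lambda^+$, pad with particles on the left and holes
on the right. Add a constant to the height so that
$\max_{|x|\le n}\omega_x(0)=1$. By monotonicity we may raise the height
on $[-n,n]$, by integer amounts, to the largest one with
$w\xi(x)\le\theta x$. The resulting configuration has density
$\theta/w\in[2/5,3/5]$ in this window, up to one particle in each
interval. Seen from any of its corners, the defects satisfy
$l\le\frac35x_l+1$, so that $\mc V\le C$. There are at most $2n+1$
corners, each of weight at most $1$. Finally $\omega_0(t)\le\Phi(t)$,
because $0<\theta<w$ forces the maximum of $\omega_x$ to be attained at
a corner. By \eqref{e:up},
$\bb E_\eta\,\omega_0(t)\le Cn\,e^{t(\Lambda+C_0\eps^3)}$, which
completes the proof.
\end{proof}

\end{document}
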